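\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Ide}{\mathsf{I}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\el}[3]{\langle #1,#2,#3\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorem*}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title[The isomorphism problem for simple groups]{The isomorphism problem for finitely presented simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

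\begin{abstract}
We prove that no algorithm decides whether two finitely presented simple groups are isomorphic, even when both are of type $F_\infty$ and one of them is fixed. The groups are told apart by a homological invariant of the groupoid of a self-similar action. We also show that isomorphism of these groups is a universal computably enumerable equivalence relation.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Kuz} Kuznetsov showed that a finitely presented simple group has solvable word problem. Later Scott \cite{Sco2} constructed a finitely presented simple group with unsolvable conjugacy problem. This leaves the last of Dehn's three problems: is there an algorithm that, given two finite presentations known to define simple groups, decides whether the groups are isomorphic? To our knowledge this question has remained open (see \cite{Mil2} for a survey of decision problems in restricted classes of groups).

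The isomorphism problem is unsolvable for arbitrary finitely presented groups \cite{Adi,Rab}, and it stays unsolvable for residually finite groups \cite{Mil1}, for finitely presented subgroups of products of hyperbolic groups \cite{BM} and for (free abelian)-by-free groups \cite{Lev}. None of these constructions produces simple groups. The method of Adian and Rabin, in particular, rests on a collapse that no algorithm can detect, while the word problem is uniformly solvable for presentations of simple groups.

On the positive side, several families of Thompson-like groups have been classified by computable invariants. Pardo \cite{Par} completed the classification of the Higman--Thompson groups begun in \cite{Hig}, and Dicks and Mart\'inez-P\'erez \cite{DM} treated their higher dimensional versions. The topological full groups of irreducible shifts of finite type, and their simple commutator subgroups, are classified by the zeroth homology group of the groupoid, the class of the unit and a determinant \cite{Mat,MM}.

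In \cite{Ort} Ortega computed the homology of the Katsura--Exel--Pardo groupoids, which come from self-similar actions of $\ZZ$, and used it to distinguish groupoids with the same $K$-theory. His computation has two steps. The homology of the kernel of the canonical cocycle $\rho$ is an inductive limit, and the homology of the whole groupoid is then read off from the map $\Ide-\hat\rho$, where $\hat\rho$ is the dual action. The result is expressed by matrices that one is free to prescribe. Here we run this argument for a homology group that also records isotropy. The relevant matrix is then indexed by the conjugacy classes of the self-similar group, and we prescribe it so that its cokernel answers an instance of the conjugacy problem. This gives our main result.

\begin{theorem*}
\leavevmode
\begin{enumerate}
\item There are a simple group $S$ of type $F_\infty$, and a computable sequence of finite presentations of simple groups $S_n$ of type $F_\infty$, such that the set $\{n: S_n\cong S\}$ is not computable.
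\item For every computably enumerable equivalence relation $R$ on $\NN$ there is a computable sequence of finite presentations of simple groups $T_n$ of type $F_\infty$ such that $T_m\cong T_n$ if and only if $m\mathrel{R}n$.
\end{enumerate}
In particular, the isomorphism problem for finitely presented simple groups is unsolvable.
\end{theorem*}

Isomorphism of finitely presented groups is computably enumerable, so part (2) cannot be improved. For arbitrary finitely presented groups the corresponding statement goes back to Miller \cite{Mil1}.

Our simple groups are commutator subgroups of R\"over--Nekrashevych groups, a construction that originates with Scott \cite{Sco1}. The self-similar group with unsolvable conjugacy problem that we feed into it is of the kind found in \cite{BMV,SV}, and rests on Mihailova's subgroups \cite{Mih}. Miller and Steinberg \cite{MS} have computed the ordinary homology for general self-similar actions, and our invariant is a relative of the Hochschild homology of Steinberg algebras studied in \cite{ACM}. What we add is the use of such an invariant to reduce conjugacy to isomorphism.

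Section 1 collects what we need about self-similar groups, including an explicit presentation of the associated R\"over--Nekrashevych group. In Section 2 we define the invariant and compute it, first for the kernel of $\rho$ and then for the whole groupoid. Section 3 contains the reduction (Theorem \ref{reduction}) and the proof of part (1). Part (2) is deduced in Section 4.

\section{Basics on self-similar groups.}

In this section we fix notation, state the known results that we use, and prove two preparatory lemmas.

Let $X$ be a finite set with $d\geq 2$ elements. We write $X^*$ for the set of finite words and $X^\omega$ for the Cantor space of infinite words. The \emph{cone} of $\mu\in X^*$ is $Z(\mu)=\mu X^\omega$, and its \emph{level} is the length $|\mu|$. Two words are \emph{incomparable} if their cones are disjoint.

\begin{definition}
A \emph{self-similar action} of a group $H$ over $X$ consists of an action of $H$ on $X$ and a map $H\times X\to H$, $(h,x)\mapsto h|_x$, with
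$$(gh)|_x=g|_{h(x)}\,h|_x\,,$$
such that the action on $X^\omega$ defined recursively by $h(x\xi)=h(x)\,h|_x(\xi)$ is faithful. A group is \emph{self-similar} if it has such an action.
\end{definition}

The same recursion defines $h(\mu)$ and $h|_\mu$ for finite words $\mu$. Given $\mu,\nu\in X^*$ and $h\in H$ we have the \emph{elementary map}
$$\el{\mu}{h}{\nu}:Z(\nu)\to Z(\mu)\,,\qquad \nu\xi\mapsto \mu\, h(\xi)\,.$$
Since the action is faithful, this map determines the triple $(\mu,h,\nu)$. We call it a \emph{prefix replacement} if $h=1$. Every elementary map can be subdivided:
\begin{equation}\label{subdivision}
\el{\mu}{h}{\nu}=\bigsqcup_{x\in X}\el{\mu h(x)}{h|_x}{\nu x}\,.
\end{equation}

The \emph{groupoid of the action} is the groupoid $\G$ of germs of elementary maps. It need not be Hausdorff, and this will play no role. Two elementary maps with a common germ have a common piece after subdivision, so sending a germ of $\el{\mu}{h}{\nu}$ to $|\mu|-|\nu|$ defines a homomorphism $\rho:\G\to\ZZ$.

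For any groupoid $\G$ of germs of local homeomorphisms of a Cantor space, let $\B(\G)$ be the set of homeomorphisms between clopen sets all of whose germs lie in $\G$. These are the compact open bisections of $\G$. For the groupoid of a self-similar action, compactness shows that each $U\in\B(\G)$ is a finite disjoint union of elementary maps. Any two such decompositions have a common refinement by repeated use of (\ref{subdivision}): subdivide until all the domains are cones of the same level.

The \emph{R\"over--Nekrashevych group} $W$ of the action consists of the elements of $\B(\G)$ with domain and range $X^\omega$. The elements of $W$ that are unions of prefix replacements form the Higman--Thompson group $V=V_{d,1}$. We will use the following results.
\begin{enumerate}
\item[(A)] The Higman--Thompson groups $V_{d,r}$ are finitely presented and have finite abelianization \cite{Hig}.
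\item[(B)] The commutator subgroup $[W,W]$ is simple \cite[Theorem 9.11]{Nek1}.
\item[(C)] If $H$ is of type $F_n$, then so is $W$ \cite[Theorem 4.15]{SWZ}.
\item[(D)] Call a group $\Gamma$ of homeomorphisms of a Cantor space \emph{locally dense} if, for every open set $O$ and every $\xi\in O$, the orbit of $\xi$ under the elements of $\Gamma$ supported in $O$ is dense in a neighbourhood of $\xi$. Every isomorphism between two locally dense groups is conjugation by a homeomorphism (Rubin's theorem \cite{Rub}, see also \cite{BEM}).
\end{enumerate}

\begin{lemma}\label{spatial}
Consider two self-similar actions, with groupoids $\G_1,\G_2$ and R\"over--Nekrashevych groups $W_1,W_2$. If $[W_1,W_1]\cong[W_2,W_2]$, then there is a homeomorphism of the unit spaces that conjugates $\G_1$ onto $\G_2$.
\end{lemma}
\begin{proof}
Fix one of the actions. Let $K_1,K_2,K_3$ be disjoint cones, and let $U:K_1\to K_2$ and $U':K_2\to K_3$ be elementary maps. The two involutions that extend $U\sqcup U^{-1}$ and $U'\sqcup U'^{-1}$ by the identity generate a symmetric group of order $6$ in $W$. One of its $3$-cycles agrees with $U$ on $K_1$, and it belongs to $[W,W]$.

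Taking the three cones inside a given open set, we see that $[W,W]$ is locally dense. We also see that every germ in $\G$ whose source and range differ is a germ of an element of $[W,W]$. Any other germ is a product of two such germs. So $\G$ is the groupoid of germs of $[W,W]$, and the lemma follows from (D).
\end{proof}

It is known that $W$ is finitely presented whenever $H$ is \cite{Sco1}. We need to know how the presentation depends on the action, so we include a proof. The relations are of the kind used in \cite{Sco1,Nek2}.

Assume that $d\geq3$, and fix distinct letters $x_0,x_1$. The number of cones in a partition of $X^\omega$ is $1$ modulo $d-1$, and subdividing a cone raises this number by $d-1$. Hence for every non-empty word $\mu$ there is $v_\mu\in V$ extending $\el{\mu}{1}{x_0}$, and we take $v_{x_0}=1$. Since two disjoint cones never cover $X^\omega$, the same count shows that for incomparable $\mu,\nu$ some element of $V$ extends both $\el{\mu}{1}{x_0}$ and $\el{\nu}{1}{x_1}$.

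The subgroup $V_0\leq V$ that fixes $Z(x_0)$ pointwise is a copy of $V_{d,d-1}$, so it has a finite generating set $T_0$. For $h\in H$ let $\pi_\mu(h)\in V$ be given by $\mu x\xi\mapsto\mu h(x)\xi$ on $Z(\mu)$ and by the identity elsewhere. In the free product $V*H$ we write $\lambda_\mu(h)=v_\mu hv_\mu^{-1}$.

\begin{lemma}\label{presentation}
Let $d\geq 3$ and let $T$ be a generating set of $H$. Then $W$ is the quotient of $V*H$ by the relations
\begin{enumerate}
\item[(R1)] $[h,v]=1$ for $h\in T$ and $v\in T_0$,
\item[(R2)] $[\lambda_{x_0}(g),\lambda_{x_1}(h)]=1$ for $g,h\in T$,
\item[(R3)] $h=\pi_{x_0}(h)\prod_{x\in X}\lambda_{x_0x}(h|_x)$ for $h\in T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\widetilde W$ be the quotient. Map $V$ to $W$ by inclusion, and map $h\in H$ to the extension of $\el{x_0}{h}{x_0}$ by the identity. The relations hold in $W$, so we get a homomorphism $\widetilde W\to W$, which sends $\lambda_\mu(h)$ to the extension of $\el{\mu}{h}{\mu}$. It is onto. Indeed, an element $\bigsqcup_i\el{\mu_i}{h_i}{\nu_i}$ of $W$, with all $\nu_i$ non-empty, is the image of $v\prod_i\lambda_{\nu_i}(h_i)$ for $v=\bigsqcup_i\el{\mu_i}{1}{\nu_i}$.

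We now work in $\widetilde W$. By (R1) the groups $H$ and $V_0$ commute, so
\begin{equation}\label{move}
v\lambda_\nu(h)v^{-1}=\lambda_\mu(h)\qquad\text{whenever $v\in V$ extends $\el{\mu}{1}{\nu}$.}
\end{equation}
Together with (R2), this shows that $\lambda_\mu(H)$ and $\lambda_\nu(H)$ commute for all incomparable $\mu,\nu$. These two facts and the identity $(gh)|_x=g|_{h(x)}h|_x$ imply that the right side of (R3) is multiplicative in $h$. So (R3) holds for all $h\in H$, and conjugating by $v_\mu$ gives
$$\lambda_\mu(h)=\pi_\mu(h)\prod_{x\in X}\lambda_{\mu x}(h|_x)\,.$$

Call a product $p=\prod_i\lambda_{\nu_i}(h_i)$ \emph{diagonal} if the $\nu_i$ are non-empty and pairwise incomparable. Applying the last formula repeatedly, for every large $n$ we can write
\begin{equation}\label{raise}
p=\pi\prod_{\mu\in X^n}\lambda_\mu(h_\mu)\,,
\end{equation}
where $\pi\in V$ permutes the cones of level $n$ by prefix replacements.

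We claim that every element of $\widetilde W$ has the form $vp$ with $v\in V$ and $p$ diagonal. The elements of $V$ and of $H$ have this form, so it suffices to treat a product $vp\,v'p'$. Write $p$ as in (\ref{raise}), with $n$ so large that $v'^{-1}$ is a prefix replacement on every cone of level $n$. By (\ref{move}) we get $pv'=\pi v'p''$ with $p''$ diagonal. Next write $p''=\pi_1q_1$ and $p'=\pi_2q_2$ as in (\ref{raise}), at a common level. Then $p''p'=\pi_1\pi_2(\pi_2^{-1}q_1\pi_2)q_2$, and $(\pi_2^{-1}q_1\pi_2)q_2$ is diagonal. This proves the claim.

Finally, suppose that $vp$ maps to the identity. Write $p$ as in (\ref{raise}), with $n$ so large that $v$, and hence $v\pi$, is a prefix replacement on every cone of level $n$. For $\mu\in X^n$ the image of $vp$ acts on $Z(\mu)$ as $\el{\mu'}{h_\mu}{\mu}$ for some $\mu'$, so $h_\mu=1$. Thus $vp=v\pi$ is an element of $V$ acting trivially, and $vp=1$.
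\end{proof}

\section{The loop homology.}

The zeroth homology group of an ample groupoid is generated by the compact open sets of units, modulo additivity and conjugation. We replace the units by a larger set of loops.

\begin{definition}\label{loop}
Let $\G$ be a groupoid of germs of local homeomorphisms of a Cantor space. The germ of $U\in\B(\G)$ at $\xi$ is \emph{neutral} if $U(\xi)=\xi$ and $\xi$ has arbitrarily small clopen neighbourhoods $K$ with $U(K)=K$. The \emph{loop homology} $L(\G)$ is the abelian group with generators $[U]$, for $U\in\B(\G)$, and relations
\begin{enumerate}
\item[(L1)] $[U]=[U_1]+[U_2]$ if $U=U_1\sqcup U_2$,
\item[(L2)] $[BUB^{-1}]=[U]$ if the domain of $B\in\B(\G)$ contains the domain and the range of $U$,
\item[(L3)] $[U]=0$ if $U$ has no neutral germ.
\end{enumerate}
\end{definition}

The definition is purely topological. So a homeomorphism conjugating $\G_1$ onto $\G_2$ induces an isomorphism $L(\G_1)\cong L(\G_2)$.

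For the rest of the section $\G$ is the groupoid of a self-similar action of $H$ over $X$, and $\K=\ker\rho$. Following \cite[Section 2]{Ort}, we compute the invariant for $\K$ and then pass to $\G$ by means of the dual action.

\begin{lemma}\label{neutral}
The map $\el{\mu}{h}{\nu}$ has a neutral germ if and only if $\mu=\nu$ and $h$ fixes a point of $X^\omega$.
\end{lemma}
\begin{proof}
If $|\mu|\neq|\nu|$, the map multiplies the uniform Bernoulli measure by a constant different from $1$, so it leaves no non-empty clopen set invariant. If $|\mu|=|\nu|$ and $\mu\neq\nu$, it has no fixed point. If $\mu=\nu$, it preserves every sufficiently small cone around each of its fixed points.
\end{proof}

Let $C$ be the free abelian group on the set of conjugacy classes of $H$, and write $\bar h\in C$ for the class of $h$. We define
$$\Phi:C\to C\,,\qquad \Phi(\bar h)=\sum_{x\in X,\ h(x)=x}\overline{h|_x}\,.$$
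This is well defined, because $(ghg^{-1})|_{g(x)}=g|_x\,h|_x\,(g|_x)^{-1}$ when $h(x)=x$. By induction, $\Phi^k(\bar h)$ is the sum of the classes $\overline{h|_\mu}$ over the words $\mu\in X^k$ fixed by $h$.

Let $D=\varinjlim(C,\Phi)$, with canonical maps $\varphi_n:C\to D$ for $n\geq 0$, so that $\varphi_{n+1}\Phi=\varphi_n$. The \emph{dual action} is the automorphism $\hat\rho$ of $D$ given by $\hat\rho\varphi_n=\varphi_{n+1}$.

\begin{lemma}\label{trace}
There is a map $t:\B(\G)\to D$, additive on disjoint unions, with
$$t(\el{\mu}{h}{\nu})=\begin{cases}\varphi_{|\mu|}(\bar h)&\text{if }\mu=\nu\,,\\ 0&\text{if }\mu\neq\nu\,.\end{cases}$$
It vanishes on the maps with no neutral germ. For $B$ and $U$ as in \textup{(L2)}, the difference $t(BUB^{-1})-t(U)$ lies in $(\Ide-\hat\rho)D$, and it is zero if $B\in\B(\K)$.
\end{lemma}
\begin{proof}
We have $\mu h(x)=\nu x$ exactly when $\mu=\nu$ and $h(x)=x$. Since $\varphi_{|\mu|+1}\Phi=\varphi_{|\mu|}$, the formula for $t$ is compatible with (\ref{subdivision}). Any two decompositions of $U$ into elementary maps have a common refinement, so $t$ extends additively to $\B(\G)$.

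Suppose that $U$ has no neutral germ, and let $\el{\mu}{h}{\mu}$ be a piece of $U$. By Lemma \ref{neutral}, $h$ has no fixed point in $X^\omega$. By compactness there is a $k$ such that $h$ fixes no word of length $k$. Then $\Phi^k(\bar h)=0$, so $\varphi_{|\mu|}(\bar h)=0$. Hence $t(U)=0$.

For the last statement we subdivide $U$. We may then assume that $U=\el{\mu}{h}{\nu}$, and that $B$ restricts to elementary maps $\el{\mu'}{g'}{\mu}$ on $Z(\mu)$ and $\el{\nu'}{g}{\nu}$ on $Z(\nu)$. Then
$$BUB^{-1}=\el{\mu'}{g'hg^{-1}}{\nu'}\,.$$
As $B$ is injective, $\mu'=\nu'$ if and only if $\mu=\nu$. If $\mu\neq\nu$, both values of $t$ are zero. If $\mu=\nu$, then $g'=g$ and $t(BUB^{-1})=\hat\rho^{\,|\mu'|-|\mu|}\,t(U)$. The exponent is zero when $B\in\B(\K)$.
\end{proof}

\begin{proposition}\label{kernel}
The map $t$ induces an isomorphism $L(\K)\cong D$.
\end{proposition}
\begin{proof}
By Lemma \ref{trace}, $t$ induces a homomorphism $L(\K)\to D$. In the other direction, put
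$$j(\varphi_n(\bar h))=[\el{\mu}{h}{\mu}]\in L(\K)\,,\qquad \mu\in X^n\,.$$
Conjugating by the maps $\el{\mu'}{g}{\mu}$ with $|\mu'|=n$, we see that the right side depends only on $n$ and $\bar h$. By Lemma \ref{neutral} and (L3), $[\el{\mu}{h}{\nu}]=0$ whenever $\mu\neq\nu$. So (\ref{subdivision}) shows that $j$ is compatible with the relation $\varphi_n=\varphi_{n+1}\Phi$, and $j:D\to L(\K)$ is well defined. It is onto, because the classes of elementary maps generate $L(\K)$. Since $tj$ is the identity, both maps are isomorphisms.
\end{proof}

The next statement is the counterpart, for the loop homology, of the last terms of the exact sequence in \cite[Lemma 1.3]{Ort}.

\begin{proposition}\label{exact}
Identify $L(\K)$ with $D$. The inclusion $\K\subseteq\G$ gives an exact sequence
$$L(\K)\xrightarrow{\ \Ide-\hat\rho\ }L(\K)\longrightarrow L(\G)\longrightarrow 0\,.$$
Therefore $L(\G)\cong\coker(\Ide-\Phi:C\to C)$.
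\end{proposition}
\begin{proof}
By Lemma \ref{neutral}, $L(\G)$ is generated by the classes $[\el{\mu}{h}{\mu}]$, so $L(\K)\to L(\G)$ is onto. In $\G$ we may conjugate by $\el{\mu'}{1}{\mu}$ for words of any lengths, so this map vanishes on $(\Ide-\hat\rho)D$. We obtain a surjection $D/(\Ide-\hat\rho)D\to L(\G)$. By Lemma \ref{trace}, $t$ induces a left inverse of it, which proves exactness.

For $y\in C$ we have $\varphi_0(y-\Phi y)=\varphi_1(\Phi y)-\varphi_0(\Phi y)\in(\Ide-\hat\rho)D$. So $\varphi_0$ induces a map $\coker(\Ide-\Phi)\to D/(\Ide-\hat\rho)D$. Its inverse sends the class of $\varphi_n(y)$ to the class of $y$.
\end{proof}

\section{The simple groups $S_b$.}

We now choose the action so as to prescribe $\Ide-\Phi$ modulo $8$.

Let $H_0$ be a finitely presented group with a self-similar action over $Y_0$, and fix $a\in H_0$. Put $H=H_0\times\ZZ$. Let $\epsilon:H\to\ZZ$ be the projection, and let $c$ be the generator of the second factor with $\epsilon(c)=1$. The group $\ZZ$ acts self-similarly over $\{0,1\}$ by addition on the $2$-adic integers, so $H$ has a self-similar action over $Y=Y_0\times\{0,1\}$. For $b\in H_0$ we have the endomorphism
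$$f_b:H\to H\,,\qquad f_b(h)=b^{\epsilon(h)}\,.$$

Consider the alphabet
$$X=(Y\times\{1,\dots,8\})\sqcup\{p_1,p_2,p_3\}\sqcup\{q_1,\dots,q_7\}\sqcup\{r\}\,.$$
We let $H$ act on $X$ by $h(y,i)=(h(y),i)$, fixing the other eleven letters. Given $b\in H_0$, we put
$$h|_{(y,i)}=h|_y\,,\qquad h|_{p_i}=h\,,\qquad h|_{q_i}=f_a(h)\,,\qquad h|_r=f_b(h)\,.$$
The identity $(gh)|_x=g|_{h(x)}h|_x$ holds. The action on $X^\omega$ is faithful, because it is already faithful on $(Y\times\{1\})^\omega$. So this is a self-similar action. We write $\G_b$ for its groupoid and $W_b$ for its R\"over--Nekrashevych group, and we define
$$S_b:=[W_b,W_b]\,.$$

The first lemma is an instance of the usual change of basis for self-similar actions \cite[Chapter 2]{Nek3}.

\begin{lemma}\label{conjugate}
If $b$ and $b'$ are conjugate in $H_0$, then $S_b\cong S_{b'}$.
\end{lemma}
\begin{proof}
Let $b'=gbg^{-1}$, and denote by $\alpha$ and $\alpha'$ the actions of $H$ defined by $b$ and $b'$. By induction on the length, define a bijection $\theta$ of $X^*$ that fixes the empty word and satisfies
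$$\theta(x\mu)=x\,\theta(\mu)\quad\text{for }x\neq r\,,\qquad \theta(r\mu)=r\,\alpha'_g(\theta(\mu))\,.$$
It preserves lengths and prefixes, so it induces a homeomorphism of $X^\omega$.

We check that $\theta\alpha_h=\alpha'_h\theta$, again by induction on the length. For words starting with $x\neq r$ this is immediate, since $h(x)\neq r$ and $h|_x$ is the same for both actions. For the letter $r$, with $k=\epsilon(h)$,
$$\theta\alpha_h(r\mu)=r\,\alpha'_g\theta\alpha_{b^k}(\mu)=r\,\alpha'_{gb^k}\theta(\mu)=r\,\alpha'_{b'^k}\alpha'_g\theta(\mu)=\alpha'_h\theta(r\mu)\,.$$

Let $\sigma_x(\xi)=x\xi$. Then $\theta\sigma_x\theta^{-1}=\sigma_x$ for $x\neq r$, and $\theta\sigma_r\theta^{-1}=\sigma_r\alpha'_g$. Each of the two groupoids is generated by the germs of the maps $\sigma_x$ and of the action of $H$. So $\theta$ conjugates $\G_b$ onto $\G_{b'}$, and hence $S_b$ onto $S_{b'}$.
\end{proof}

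\begin{proposition}\label{detect}
The group $L(\G_b)$ has a quotient isomorphic to $\ZZ/4$ if and only if $b$ is not conjugate to $a$ in $H_0$.
\end{proposition}
\begin{proof}
Let $\Phi_Y:C\to C$ be the map associated to the action over $Y$, and let $F_a,F_b:C\to C$ be induced by $f_a,f_b$. Then $\Phi=8\Phi_Y+3\Ide+7F_a+F_b$, that is,
$$\Phi-\Ide=2\Ide+(F_b-F_a)+8(\Phi_Y+F_a)\,.$$
By Proposition \ref{exact}, the homomorphisms $L(\G_b)\to\ZZ/4$ correspond to the class functions $\tau:H\to\ZZ/4$ with
\begin{equation}\label{tau}
2\tau(h)+\tau(b^{\epsilon(h)})-\tau(a^{\epsilon(h)})=0\qquad\text{for all }h\in H\,.
\end{equation}
If $b$ is conjugate to $a$, then (\ref{tau}) reads $2\tau=0$. So none of these homomorphisms is onto.

Suppose that $b$ is not conjugate to $a$ in $H_0$, and hence not in $H$. For $h\in H_0$, put $\tau(h)=2$ if $h$ is conjugate to $b$, and $\tau(h)=0$ otherwise. For $h\notin H_0$, put $\tau(h)=1$ if $\tau(b^{\epsilon(h)})\neq\tau(a^{\epsilon(h)})$, and $\tau(h)=0$ otherwise. This is a class function on $H$.

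Equation (\ref{tau}) holds for $h\in H_0$, since then $2\tau(h)=0$ and $\epsilon(h)=0$. It holds for $h\notin H_0$, since $\tau(b^{\epsilon(h)})-\tau(a^{\epsilon(h)})$ is $2$ or $0$ according as $\tau(h)$ is $1$ or $0$. Finally $\tau(b)=2$ and $\tau(a)=0$, so $\tau(c)=1$ and the corresponding homomorphism is onto.
\end{proof}

\begin{lemma}\label{finite}
The subgroup $S_b$ has finite index in $W_b$.
\end{lemma}
\begin{proof}
The formula $\Psi(h)=\sum_{x\in X}h|_x$ defines an endomorphism of the finitely generated abelian group $H^{\ab}$. By Lemma \ref{presentation}, the quotient of $W_b^{\ab}$ by the image of the finite group $V^{\ab}$ is a quotient of $\coker(\Psi-\Ide)$. So it is enough to show that $\Psi-\Ide$ has non-zero determinant on $H^{\ab}$ modulo torsion.

Counting letters as before, we have $\Psi-\Ide=2\Ide+\delta+8\Theta$, where $\Theta$ is an endomorphism of $H^{\ab}$ and $\delta$ is the difference of the maps induced by $f_b$ and $f_a$. Since $\epsilon(a)=\epsilon(b)=0$, we have $\delta^2=0$. Therefore
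$$(2\Ide-\delta)(\Psi-\Ide)=4\bigl(\Ide+2(2\Ide-\delta)\Theta\bigr)\,,$$
and the map in parentheses on the right has odd determinant.
\end{proof}

\begin{theorem}\label{reduction}
Let $H_0$ be a finitely presented self-similar group, and let $a\in H_0$. There is an algorithm that, given a word representing $b\in H_0$, returns a finite presentation of a simple group $S_b$, in such a way that:
\begin{enumerate}
\item if $b$ and $b'$ are conjugate in $H_0$, then $S_b\cong S_{b'}$,
\item $S_b\cong S_a$ if and only if $b$ is conjugate to $a$ in $H_0$,
\item if $H_0$ is of type $F_\infty$, then so is $S_b$.
\end{enumerate}
\end{theorem}
\begin{proof}
The group $S_b$ is simple by (B). Statement (1) is Lemma \ref{conjugate}, and (3) follows from (C) and Lemma \ref{finite}. If $S_b\cong S_a$, then $L(\G_b)\cong L(\G_a)$ by Lemma \ref{spatial}. By Proposition \ref{detect} the second group has no quotient $\ZZ/4$, so neither has the first, and $b$ is conjugate to $a$. Together with (1), this proves (2).

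It remains to describe the algorithm. The alphabet $X$ and the groups $V$ and $H$ do not depend on $b$. Fix finite presentations of $V$ and $H$, where the generating set $T$ of $H$ consists of $c$ and generators of $H_0$. Lemma \ref{presentation} gives a finite presentation of $W_b$. The only datum in it that depends on $b$ is the element $c|_r=b$, which occurs in relation (R3) for $c$. All the other relators, and the rest of that one, are finitely many fixed words, which we build into the algorithm. So we obtain a presentation of $W_b$ by substituting the given word for $b$.

From this presentation we compute the abelianization of $W_b$, which is finite by Lemma \ref{finite}. The Reidemeister--Schreier procedure then gives a finite presentation of the kernel $S_b$.
\end{proof}

To apply the theorem we need a suitable group $H_0$. The following is a variant of the examples in \cite{BMV,SV}.

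\begin{lemma}\label{base}
Let $Q=F/N$ be a finitely presented group, with $F$ free of finite rank. There are a self-similar group $H_0$ of type $F_\infty$ and a computable map $w\mapsto b_w$, from $F$ to words in the generators of $H_0$, such that:
\begin{enumerate}
\item if $w$ and $w'$ have the same image in $Q$, then $b_w$ and $b_{w'}$ are conjugate,
\item $b_w$ is conjugate to $b_1$ only if $w\in N$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $M=\{(u,v)\in F\times F: uv^{-1}\in N\}$ is generated by the pairs $(s,s)$, for $s$ in a basis of $F$, and the pairs $(z,1)$, for $z$ in a finite set of defining relators of $Q$ (\cite{Mih}, see also \cite[Chapter IV]{LS}). Choose a free group $E$ of finite rank that maps onto $M$, and embed both $F$ and $E$ in $SL_2(\ZZ)$.

The group $M$ acts on the additive group of matrices $M_2(\ZZ)$ by $(u,v)\cdot A=uAv^{-1}$. Let $E$ act on $M_2(\ZZ)$ through $M$, and on $\ZZ^2$ through its embedding in $SL_2(\ZZ)$. This gives a faithful action on $M_2(\ZZ)\oplus\ZZ^2\cong\ZZ^6$, and we put
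$$H_0=\ZZ^6\rtimes E\,.$$
It is an extension of groups of type $F_\infty$, so it is of type $F_\infty$.

That $H_0$ is self-similar is standard (cf.\ \cite{BrS}). It acts faithfully by affine maps on $\ZZ_2^6$, where $\ZZ_2$ denotes the $2$-adic integers. Binary expansion identifies $\ZZ_2^6$ with $Y_0^\omega$, for $Y_0=\{0,1\}^6$. Let $h(\xi)=P\xi+m$ and $y\in Y_0$, and write $Py+m=y'+2m'$ with $y'\in Y_0$ and $m'\in\ZZ^6$. Then $h(y+2\xi)=y'+2(P\xi+m')$, and the map $\xi\mapsto P\xi+m'$ again belongs to $H_0$.

For $w\in F\subseteq M_2(\ZZ)$, let $b_w$ be the vector $(w,0)\in\ZZ^6\leq H_0$. A word for it is read off from the entries of the matrix $w$. Two vectors are conjugate in $H_0$ exactly when they lie in the same $E$-orbit. So $b_w$ and $b_{w'}$ are conjugate if and only if $w'=uwv^{-1}$ for some $(u,v)\in M$. For (1) take $(u,v)=(w'w^{-1},1)$. For (2), observe that $w=uv^{-1}$ with $(u,v)\in M$ implies $w\in N$.
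\end{proof}

\begin{theorem}\label{word}
Let $Q=F/N$ be a finitely presented group, with $F$ free of finite rank. There is an algorithm that, given $w\in F$, returns a finite presentation of a simple group $S(w)$ of type $F_\infty$, such that the isomorphism class of $S(w)$ depends only on the image of $w$ in $Q$, and
$$S(w)\cong S(1)\qquad\text{if and only if}\qquad w\in N\,.$$
\end{theorem}
\begin{proof}
Apply Theorem \ref{reduction} to the group $H_0$ of Lemma \ref{base}, with $a=b_1$, and put $S(w)=S_{b_w}$.
\end{proof}

By the Novikov--Boone theorem \cite[Chapter IV]{LS} we can take $Q$ with unsolvable word problem. Enumerating the elements of $F$ and putting $S=S(1)$, we obtain part (1) of the theorem in the Introduction.

\section{Final remarks}

In this last section we deduce part (2) from Theorem \ref{word}, by a general principle of computability theory.

An equivalence relation $\sim$ on $\NN$ is \emph{precomplete} if for every partial computable function $\psi$ there is a total computable function $f$ with $f(n)\sim\psi(n)$ whenever $\psi(n)$ is defined. Clearly any equivalence relation that contains a precomplete one is precomplete. We use two known facts (see the survey \cite{ABS}).
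\begin{enumerate}
\item[(E)] There is a computably enumerable precomplete equivalence relation with more than one class.
\item[(F)] Every such relation $\sim$ is \emph{universal}: for each computably enumerable equivalence relation $R$ there is a computable function $f$ such that $m\mathrel{R}n$ if and only if $f(m)\sim f(n)$ (Bernardi and Sorbi \cite{BS}).
\end{enumerate}

\begin{proposition}\label{universal}
For every computably enumerable equivalence relation $R$ on $\NN$ there is a computable sequence of finite presentations of simple groups $T_n$ of type $F_\infty$ such that $T_m\cong T_n$ if and only if $m\mathrel{R}n$.
\end{proposition}
\begin{proof}
Let $\sim$ be as in (E). The group with generators $z_0,z_1,\dots$ and relations $z_m=z_n$ for $m\sim n$ is recursively presented, and it is free on the set of classes of $\sim$. The Higman--Neumann--Neumann embedding places it in a recursively presented group on two generators, with each $z_n$ sent to an explicit word. By Higman's embedding theorem that group embeds in a finitely presented group $Q=F/N$ (see \cite[Chapter IV]{LS} for both results). So there is a computable sequence $w_n\in F$ such that $w_m$ and $w_n$ have the same image in $Q$ if and only if $m\sim n$.

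Let $P_n=S(w_nw_0^{-1})$ be the groups given by Theorem \ref{word}, and write $m\approx n$ if $P_m\cong P_n$. The relation $\approx$ is computably enumerable, since one can search for an isomorphism between two finitely presented groups. By Theorem \ref{word} it contains $\sim$, so it is precomplete. By the same theorem, $n\approx 0$ if and only if $n\sim 0$, so it has more than one class. By (F) there is a computable $f$ such that $m\mathrel{R}n$ if and only if $f(m)\approx f(n)$. We put $T_n=P_{f(n)}$.
\end{proof}

Taking for $R$ the isomorphism relation on finite presentations, we see that the isomorphism problem for simple groups is exactly as hard as the general one.

\begin{corollary}
There is an algorithm that turns any finite presentation $\mathcal{P}$ into a finite presentation of a simple group $T(\mathcal{P})$ of type $F_\infty$, in such a way that $T(\mathcal{P})\cong T(\mathcal{P}')$ if and only if $\mathcal{P}$ and $\mathcal{P}'$ define isomorphic groups.
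\end{corollary}

\begin{remark}
The exact sequence of \cite{MS} for the ordinary homology of $\G_b$ involves $f_b$ only through the maps that it induces on the homology of $H$. These depend only on the class of $b$ in $H_0^{\ab}$, which is computable. This is the reason for working with loops. The proofs above also show that $\G_{b_w}$ and $\G_{b_1}$ are conjugate if and only if $w\in N$. So, in contrast with shifts of finite type \cite{MM}, the groupoids of self-similar actions have no complete invariant that can be computed and compared algorithmically.
\end{remark}

\begin{remark}
The group $S$ in our theorem is built from a group with unsolvable word problem. We do not know whether it can be replaced by a familiar group, for instance whether one can decide if a given finitely presented simple group is isomorphic to Thompson's group $V_{2,1}$.
\end{remark}

\end{document}
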